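\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\CP}{\mathscr C}
\newcommand{\GG}{\mathscr G}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Rigidity and uniformization of infinite circle patterns\\ with arbitrary intersection angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

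\begin{document}
\maketitle

\begin{abstract}
The circle patterns studied here are families of discs whose boundary circles span the face planes of a convex hyperbolic polyhedron. In 1999 Z.-X.~He proved that a locally finite pattern in the plane is determined by its overlap angles if these are at most $\pi/2$, and announced an extension to all angles below $\pi$. The extensions known so far require uniform bounds on the angles.

We prove rigidity without any bound on angles, degrees or radii. In particular, a discrete set whose convex hull is the plane is determined up to similarity by the combinatorics and the intersection angles of its Delaunay circles. We also show that on an infinite cell decomposition of the plane, Rivin's conditions together with a completeness condition yield a unique ideal pattern filling either the plane or the disc. The proofs rest on a maximum principle for a nonlinear discrete Laplace equation, applied in all M\"obius coordinates.
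\end{abstract}

\section{Introduction}

An injective entire function is affine, and a simply connected plane domain is conformally equivalent to the plane $\C$ or to the unit disc $\D$. Both facts have counterparts for circle packings. Rodin and Sullivan~\cite{RS87} proved that the hexagonal packing is rigid and deduced the convergence of packings to the Riemann map. Schramm~\cite{Sch91} extended rigidity to all triangulated packings which fill the plane. Uniformization theorems are due to Beardon and Stephenson~\cite{BS90} and to He and Schramm~\cite{HS93}.

In a \emph{circle pattern} neighboring discs may overlap. We measure the overlap by the angle $\theta$ between the two radii at an intersection point. Thus $\theta=\pi$ means tangency, and the overlap angle is $\pi-\theta$. The hyperbolic planes spanned by the circles bound a convex polyhedron with exterior dihedral angles $\theta$. Finite polyhedra are described in terms of their angles by the theorems of Rivin and Hodgson~\cite{RH93} and of Rivin~\cite{Ri96}. The infinite ideal case was taken up in~\cite{Ri03}.

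He~\cite{He99} proved rigidity of locally finite patterns in $\C$ for $\theta\in[\pi/2,\pi]$. He announced an extension to all $\theta\in(0,\pi]$ and to a class of infinite convex polyhedra, which to our knowledge has not appeared. For ideal patterns B\"ucking~\cite{Bu19} proved rigidity in $\D$ for all angles, and in $\C$ if $\inf\theta>0$. Ge, Yu and Zhou~\cite{GYZ25} and Ge, Jia, Yu and Zhou~\cite{GJYZ25} obtained existence, rigidity and type theorems for ideal patterns and for a class of patterns with obtuse overlaps. As far as we know, all rigidity theorems in $\C$ assume at least $\inf\theta>0$. This excludes, for instance, the Delaunay circles of a Poisson point process. The companion problem, in which the induced metric of a convex surface is given instead of its angles, is treated by Luo, Luo and Rao~\cite{LLR26}.

We remove the restrictions on the angles. Theorem~\ref{theoRigid} states that a pattern which is locally finite in $\C$ is congruent to every pattern with the same combinatorics and angles. The polyhedron may have finite and ideal vertices, and nothing is assumed about the region covered by the second pattern. Tangencies and interstices are included by adding orthogonal circles. Convexity of the polyhedron is part of our definition, and we make no claim about non-convex configurations. Theorem~\ref{theoUnif} provides existence for ideal patterns. Besides Rivin's conditions it only assumes that the angles have infinite sum along every infinite simple path.

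The main idea comes from B\"ucking's convergence proof~\cite{Bu08}. There the closing condition at a circle is read as a nonlinear Laplace equation for the radii, and the quotient of the radii of two patterns is controlled by a barrier and the maximum principle. Her barriers are obtained by Taylor expansion, which needs bounded angles. We use exact solutions instead, namely the radii of M\"obius images of the patterns. After a generic inversion of the second pattern, the quotient of the curvatures tends to infinity and therefore has no saddle. On the other hand, if the patterns are not congruent, a suitable inversion produces a saddle. The smooth model is the following: if $g$ is entire and injective, then $\log|g'(z)(z-w)^2|$ has no critical point for any $w$, and this forces $g''=0$. Moving the singular point by a M\"obius transformation is an idea of Schramm~\cite{Sch91}, and we detect saddles as in the standard proof of Tutte's embedding theorem~\cite{Tu63}. Neither extremal length nor recurrence is used.

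Section~\ref{secPatterns} contains the definitions, the Laplace equation and the comparison principles. Rigidity is proved in Section~\ref{secRigid} and uniformization in Section~\ref{secUnif}. Two facts on convex polyhedra are deferred to Appendix~\ref{secApp}.

\section{Circle patterns}\label{secPatterns}

Throughout, $\GG$ is a locally finite, strongly regular cell decomposition of $\R^2$. This means that closed cells are embedded and that two of them meet in a single closed cell or not at all. Its graph $G=(V,E)$ is infinite, planar and $3$-connected, and it has one end. From now on the word \emph{cell} refers to the $2$-cells.

A \emph{disc} is a closed round disc in $\Ch=\partial\Hy$. A disc $D_v$ determines an open half-space $H_v\subset\Hy$ with boundary plane $\Pi_v$. Two discs \emph{overlap} if their interiors meet.

\begin{definition}\label{defPattern}
A \emph{circle pattern} for $\GG$ is a family $\CP=(D_v)_{v\in V}$ of distinct discs such that $P=\Hy\setminus\bigcup_v H_v$ has interior points and the following holds.
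\begin{enumerate}[(1)]
\item Each compact subset of $\Hy$ meets only finitely many planes $\Pi_v$.
\item Each $F_v=P\cap\Pi_v$ is a convex polygon of finite area. Its sides are the sets $F_v\cap F_w$ for the neighbors $w$ of $v$, in their cyclic order.
\item For each cell $c$, the corners of the polygons $F_v$, $v\in c$, which correspond to $c$ are one and the same point $p_c\in\Hy\cup\Ch$.
\end{enumerate}
The pattern is \emph{ideal} if all $p_c$ lie in $\Ch$. It is \emph{locally finite in} an open set $U$ if all discs lie in $U$ and each compact subset of $U$ meets only finitely many of them.
\end{definition}

The \emph{angles} of $\CP$ are the exterior dihedral angles $\theta_e\in(0,\pi)$, $e\in E$, together with the exterior angles $\gamma\in(0,\pi]$ of the polygons $F_v$. Two patterns are \emph{congruent} if they differ by an isometry of $\Hy$.

\begin{remark}\label{remAngles}
The point $p_c$ is ideal exactly if the $\theta_e$ add up to $2\pi$ around $c$, and then all angles $\gamma$ at $p_c$ equal $\pi$. If $p_c\in\Hy$ and $c$ is a triangle, the link of $p_c$ is a spherical triangle and is determined by its angles. So if all finite vertices of $P$ are trivalent, $\theta$ determines all angles.
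\end{remark}

\begin{example}\label{exDelaunay}
Let $X\subset\C$ have no accumulation point in $\C$ and let its convex hull be $\C$. Take for $\GG$ the Voronoi decomposition. The Delaunay discs form an ideal pattern whose points $p_c$ are the points of $X$. It is locally finite in $\C$, since otherwise a sequence of Delaunay discs would converge to a half-plane with no point of $X$ in its interior.
\end{example}

\begin{example}\label{exThurston}
Consider discs indexed by the vertices of a triangulation, with angles $\theta\in(0,\pi]$ on the edges, as in~\cite{He99}. Cover each interstice by the disc orthogonal to its three sides. A point of tangency then lies on four circles which meet consecutively at right angles. Call the configuration \emph{convex} if the enlarged family is a circle pattern for the correspondingly enlarged decomposition. This decomposition and its angles depend only on the triangulation and on $\theta$, and all finite vertices are trivalent. Hence our rigidity theorem applies to convex configurations with arbitrary overlap angles in $[0,\pi)$.
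\end{example}

No disc of a pattern contains another one, because all $F_v$ are nonempty. By~(1), the spherical diameters of the discs tend to $0$. The \emph{limit set} $\Lambda$ consists of the points all of whose neighborhoods meet infinitely many discs. It is closed, disjoint from the open set $\bigcup_v\inn D_v$, and contained in the closure of this set. Thus $\Lambda$ is nowhere dense.

\subsection{The curvature function}

We use the hyperboloid model in $\R^{3,1}$. A disc $D$ corresponds to the unit spacelike vector $n(D)$ for which its half-space is $\{x:\sk{x}{n(D)}>0\}$. Write $n_v=n(D_v)$, so that $\sk{n_v}{n_w}=\cos\theta_{vw}$ for neighbors. For $a\in\R^{3,1}$ define the \emph{curvature function}
\[ k_a(v)=-\sk{a}{n_v}. \]
Two kinds of vectors $a$ will occur.
\begin{enumerate}
\item[(E)] $a$ is a future null vector, representing a point $z\in\Ch$. Then $k_a(v)$ is positive, zero or negative according as $z$ lies outside $D_v$, on $\partial D_v$, or in $\inn D_v$. In a coordinate with $z=\infty$, it is a fixed positive multiple of the signed Euclidean curvature of $\partial D_v$.
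\item[(H)] $a=-n(A)$ for a disc $A$. We then write $k_A$. If $A$ and $D_v$ are Euclidean discs with radii $\rho$ and $r$ and with centers at distance $d$, then
\begin{equation}\label{eqkA}
k_A(v)=\frac{\rho^2+r^2-d^2}{2\rho r}.
\end{equation}
We have $k_A(v)>1$ exactly if one of the two discs lies in the interior of the other. If $\partial D_v$ meets $\inn A$, its geodesic curvature in the hyperbolic metric of $\inn A$ is $|k_A(v)|$.
\end{enumerate}
Call $a$ \emph{regular at $v$} if $k_a(v)>0$ in case~(E), and if $D_v\subset\inn A$ in case~(H). Then the projection $a+k_a(v)n_v$ of $a$ to $n_v^\perp$ is future timelike. It equals $\mu o_v$, where $o_v\in\Pi_v$ and $\mu=(k_a(v)^2-\sk aa)^{1/2}$. Note that $o_v$ need not lie in $F_v$.

Let $w_1,\dots,w_d$ be the neighbors of $v$ in cyclic order and let $\theta_j=\theta_{vw_j}$. Let $\gamma_j$ be the exterior angle of $F_v$ between the sides $j$ and $j+1$. Set
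\begin{equation}\label{eqh}
h_j=\frac{k_a(w_j)-k_a(v)\cos\theta_j}{\mu\sin\theta_j},\qquad
\varphi_j(h)=\arccos\frac{\cos\gamma_j+h_jh_{j+1}}{\sqrt{(1+h_j^2)(1+h_{j+1}^2)}}.
\end{equation}
Let $\mathcal H\subset\R^d$ be the convex set defined by the linear inequalities
\begin{align}
h_j+h_{j+1}&>0 &&\text{if }\gamma_j=\pi,\label{eqH1}\\
\frac{h_{j+1}-h_j\cos\gamma_j}{\sin\gamma_j}+\frac{h_{j-1}-h_j\cos\gamma_{j-1}}{\sin\gamma_{j-1}}&>0 &&\text{if }\gamma_{j-1},\gamma_j<\pi.\label{eqH2}
\end{align}
It depends only on the angles.

\begin{proposition}\label{propLaplace}
If $a$ is regular at $v$, then $h\in\mathcal H$ and
\begin{equation}\label{eqLaplace}
\Phi(h):=\sum_{j=1}^d\varphi_j(h)=2\pi .
\end{equation}
Moreover, $\Phi$ is smooth on $\mathcal H$ and all its first partial derivatives are negative there.
\end{proposition}

\begin{proof}
The outer unit normals of $F_v$ in $n_v^\perp\cong\R^{2,1}$ are $m_j=(n_{w_j}-n_v\cos\theta_j)/\sin\theta_j$. They satisfy $\sk{m_j}{m_{j+1}}=\cos\gamma_j$ and $-\sk{o_v}{m_j}=h_j$. Choose coordinates with $o_v=(0,0,1)$. Then $m_j=(\bar m_j,h_j)$, where
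\[ |\bar m_j|^2=1+h_j^2,\qquad \bar m_j\cdot\bar m_{j+1}=\cos\gamma_j+h_jh_{j+1}.\]
In the Klein model, the closure of $F_v$ is the bounded Euclidean polygon $\{x:\bar m_j\cdot x\le h_j\text{ for all }j\}$. Its exterior angles are the $\varphi_j$, which gives~\eqref{eqLaplace}.

Denote the two numerators in~\eqref{eqH2} by $N_j^+$ and $N_j^-$, and put
\[ t_j^+=\frac{N_j^+}{\sqrt{(N_j^+)^2+(1+h_j^2)\sin^2\gamma_j}},\qquad
t_j^-=\frac{N_j^-}{\sqrt{(N_j^-)^2+(1+h_j^2)\sin^2\gamma_{j-1}}}.\]
The first denominator equals $|\bar m_j||\bar m_{j+1}|\sin\varphi_j$, and the second equals $|\bar m_j||\bar m_{j-1}|\sin\varphi_{j-1}$. Intersecting consecutive lines shows that side $j$ has Euclidean length $(t_j^++t_j^-)/|\bar m_j|$. Differentiating~\eqref{eqh} gives
\begin{equation}\label{eqDer}
\frac{\partial\Phi}{\partial h_j}=-\frac{t_j^++t_j^-}{1+h_j^2}.
\end{equation}

Suppose $\gamma_{j-1},\gamma_j<\pi$. As $s\mapsto s/\sqrt{1+s^2}$ is odd and increasing, $t_j^++t_j^->0$ is equivalent to~\eqref{eqH2}. If $\gamma_j=\pi$, then $m_j+m_{j+1}$ is a null vector whose product with interior points of $F_v$ is negative. So it is future directed, which is~\eqref{eqH1}. Hence $h\in\mathcal H$.

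At an arbitrary point of $\mathcal H$ no denominator vanishes. We have $t_j^\pm=1$ at an ideal corner and $|t_j^\pm|<1$ at a finite corner. Together with~\eqref{eqH2} this shows that~\eqref{eqDer} is negative in all cases.
\end{proof}

\begin{remark}
For an ideal pattern in case~(E), $\operatorname{arccot}h_j$ is half the angle, at the center of $D_v$, of the kite belonging to the edge $vw_j$. Then~\eqref{eqLaplace} reads $\sum_j\operatorname{arccot}h_j=\pi$, which is the nonlinear Laplace equation of~\cite{BS04,Bu08}. Curvatures are the appropriate variables in general because they make convexity a linear condition. The heights of convex caps play the same role in~\cite{Iz08}.
\end{remark}

\subsection{Comparison of two patterns}

In this subsection $\CP$ and $\CP'$ are circle patterns for $\GG$ with the same angles. Primes refer to $\CP'$.

\begin{lemma}[Maximum Principle]\label{lemMax}
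Let $a$ and $a'$ be regular at $v$ for $\CP$ and $\CP'$ respectively, with $\sk aa=\sk{a'}{a'}$. If $k_a(v)=k'_{a'}(v)$ and $k_a\le k'_{a'}$ at all neighbors of $v$, then $k_a=k'_{a'}$ at all neighbors of $v$.
\end{lemma}

\begin{proof}
We have $\mu=\mu'$, so $h_j\le h_j'$ for all $j$. The segment from $h$ to $h'$ lies in $\mathcal H$, and $\Phi(h)=\Phi(h')$. Proposition~\ref{propLaplace} forces $h=h'$.
\end{proof}

\begin{lemma}\label{lemCongr}
Let $a$ and $a'$ be regular at all vertices, with $\sk aa=\sk{a'}{a'}$. If $k_a\equiv k'_{a'}$, then $\CP$ and $\CP'$ are congruent.
\end{lemma}

\begin{proof}
At each vertex $v$ the numbers $h_j$ and $\varphi_j$ agree for the two patterns. So there is an isometry $L_v$ which takes $n_v,o_v,m_j$ to $n_v',o_v',m_j'$. It takes $a$ to $a'$, each $n_{w_j}$ to $n'_{w_j}$, and each corner of $F_v$ to the corresponding corner of $F_v'$.

For neighbors $v,w$, the map $L_w^{-1}L_v$ fixes $n_v$, $n_w$, $a$ and both ends of the side $F_v\cap F_w$. On the Lorentzian plane $\{n_v,n_w\}^\perp$ it is therefore a boost. It fixes the projection of $a$ to this plane, which is timelike. Hence $L_v=L_w$, and the claim follows since $G$ is connected.
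\end{proof}

\begin{lemma}[Schwarz Lemma]\label{lemSchwarz}
Let $A$ and $A'$ be discs. Suppose that $S=\{v:D_v\subset\inn A\}$ is finite and nonempty, and that $D_v'\subset\inn A'$ whenever $D_v$ meets $A$. Then $k_A(v)\le k'_{A'}(v)$ whenever $D_v$ meets $A$.
\end{lemma}

\begin{proof}
Normalize $A'$ to be the closed unit disc, and let $A_T$ be the concentric disc of radius $T\ge1$. If $D_v$ meets $A$, then $k'_{A_T}(v)>1$, and $k'_{A_T}(v)\to\infty$ as $T\to\infty$. No $D_v$ contains $A$ in its interior because $S\neq\emptyset$. So $k_A\le1$ outside $S$, and only $v\in S$ has to be considered.

Suppose the claim fails. Then there is a $T>1$ such that $k_A\le k'_{A_T}$ on $S$, with equality at some vertex. At neighbors of $S$ outside $S$ the inequality is strict. By Lemma~\ref{lemMax}, the vertices of $S$ with equality form a set which contains all its neighbors. This is impossible, since $G$ is infinite and connected.
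\end{proof}

\begin{remark}\label{remFinite}
Of $\CP$, this proof only uses that the neighbors of each $v\in S$ cut out a polygon $F_v$ with the given angles, and that no disc lies in the interior of another. It therefore also applies to the finite configurations of Section~\ref{secUnif}.
\end{remark}

\section{Rigidity}\label{secRigid}

\begin{theorem}\label{theoRigid}
Let $\CP$ and $\CP'$ be circle patterns for $\GG$ with the same angles.
\begin{enumerate}[(i)]
\item If $\CP$ is locally finite in $\C$, then $\CP$ and $\CP'$ are congruent.
\item If both patterns are locally finite in $\D$, then they are congruent.
\end{enumerate}
\end{theorem}

If both patterns are locally finite in $\C$, the congruence fixes the limit set $\{\infty\}$. So it is a similarity, possibly reversing orientation. Remark~\ref{remAngles} and Examples~\ref{exDelaunay} and~\ref{exThurston} give the following consequence.

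\begin{corollary}
A set without accumulation points in $\C$ whose convex hull is $\C$ is determined up to similarity by the combinatorics and the intersection angles of its Delaunay circles. Likewise, a convex configuration with overlap angles in $[0,\pi)$ whose enlarged family is locally finite in $\C$ is determined up to congruence, among all convex configurations, by its triangulation and its angles.
\end{corollary}

For the next two lemmas let $\CP$ be locally finite in $\C$, with radii $r_v$. Fix the null vector $a$ with $k_a(v)=1/r_v$. For a future null vector $b$ define the \emph{comparison function}
\[ q_b(v)=k'_b(v)/k_a(v). \]
Suppose $q_b(v)>0$. Lemma~\ref{lemMax}, applied to the vectors $q_b(v)a$ and $b$ in either order, gives the alternative
\begin{equation}\label{eqAlt}
\begin{gathered}
\text{either } q_b(w)=q_b(v)\text{ for all neighbors $w$ of $v$,}\\
\text{or } q_b(w^-)<q_b(v)<q_b(w^+)\text{ for two neighbors $w^\pm$ of $v$.}
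\end{gathered}
\end{equation}
Call $b$ \emph{generic} if its point lies neither in the limit set $\Lambda'$ nor on a circle of $\CP'$. Generic vectors are dense in the future null cone by Baire's theorem.

\begin{lemma}\label{lemProper}
If $b$ is generic, then $\{v:q_b(v)\le t\}$ is finite for every $t$.
\end{lemma}

\begin{proof}
Choose a coordinate for $\CP'$ in which the point of $b$ is $\infty$. Since $\infty\notin\Lambda'$, we can scale so that $D_v'\subset\D$ for all $v$ outside a finite set $W$. For these $v$ we have $q_b(v)=C\,r_v/r_v'$ with a constant $C>0$.

Fix $R>0$. For all but finitely many $v$, the disc $A$ concentric with $D_v$ and of radius $r_v+R$ meets no $D_w$ with $w\in W$. Lemma~\ref{lemSchwarz} with $A'=\overline\D$ and formula~\eqref{eqkA} give
\[ \frac{R}{2r_v}\le k_A(v)\le k'_{A'}(v)\le\frac1{r_v'} .\]
Thus $q_b(v)\ge CR/2$ for all but finitely many $v$.
\end{proof}

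\begin{lemma}\label{lemConn}
If $b$ is generic and $t>0$, then each of the sets $\{q_b<t\}$ and $\{q_b>t\}$ is connected in $G$ or empty.
\end{lemma}

\begin{proof}
Suppose that $\{q_b>t\}$ has a finite component. By~\eqref{eqAlt}, the vertices at which $q_b$ attains its maximum on this component form a set which contains all its neighbors. This is impossible. So all components are infinite. The complement of $\{q_b>t\}$ is finite and $G$ has one end, so there is only one component.

Every component of $\{q_b<t\}$ is finite. By the same argument, the minimum of $q_b$ on it is not positive. As $b$ is generic, $q_b$ has no zeros. So each component meets $\{q_b<0\}$. This is the set of all $v$ for which $\inn D_v'$ contains the point of $b$, and it is connected by Lemma~\ref{lemVisible}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoRigid}]
(i) Let $v_1,v_2,v_3$ be consecutive vertices of a cell $c$. The polygons $F_{v_2}$ and $F'_{v_2}$ have the same angle at the corner belonging to $c$. So an isometry of $\Hy$ takes $H'_{v_2}$ to $H_{v_2}$ and matches the two lines carrying the sides at this corner. This includes ideal corners, as any two pairs of asymptotic lines in a plane are congruent. Since the dihedral angles agree, we may thus assume that $D'_{v_i}=D_{v_i}$ for $i=1,2,3$. Then $q=q_a$ equals $1$ at $v_1,v_2,v_3$. By Lemma~\ref{lemCongr} it suffices to show $q\equiv1$.

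Suppose $q(x)\neq1$. As $G$ is $3$-connected, there are paths from $v_1,v_2,v_3$ to $x$ which are disjoint except for $x$. Let $Z_i$ be the longest initial part of the $i$-th path on which $q=1$. By~\eqref{eqAlt}, the last vertex of $Z_i$ has neighbors $x_i^\pm$ with $q(x_i^-)<1<q(x_i^+)$. Choose $\eta\in(0,1)$ smaller than all six numbers $|q(x_i^\pm)-1|$. For a generic $b$ sufficiently close to $a$, the sets
\[ S^+=\{q_b>1+\eta\},\qquad S^-=\{q_b<1-\eta\} \]
are disjoint from the finite sets $Z_i$, and $x_i^\pm\in S^\pm$. Both sets are connected by Lemma~\ref{lemConn}.

Add a vertex $v_c$ inside the cell $c$ and join it to $v_1,v_2,v_3$. The graph remains planar. But each of $Z_1,Z_2,Z_3$ is adjacent to each of $S^+,S^-,\{v_c\}$, and these six sets are disjoint and connected. So the graph has $K_{3,3}$ as a minor, a contradiction.

(ii) This is the argument of~\cite{He99,Bu19}. Apply Lemma~\ref{lemSchwarz} with $A=\{|z|\le\rho\}$ and $A'=\overline\D$, and let $\rho\to1$. This gives $k_{\overline\D}\le k'_{\overline\D}$. By symmetry equality holds, and Lemma~\ref{lemCongr} applies.
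\end{proof}

\section{Uniformization of ideal circle patterns}\label{secUnif}

We now regard $\theta_e$ as the length of the edge $e$.

\begin{theorem}\label{theoUnif}
Let $\theta:E\to(0,\pi)$ satisfy the following conditions.
\begin{enumerate}
\item[(R1)] The boundary of each cell has length $2\pi$.
\item[(R2)] Every other simple closed path has length greater than $2\pi$.
\item[(R3)] Every infinite simple path has infinite length.
\end{enumerate}
Then for exactly one $U\in\{\C,\D\}$ there is an ideal circle pattern for $\GG$ with angles $\theta$ which is locally finite in $U$. It covers $U$ and is unique up to congruence.
\end{theorem}

\begin{remark}
(R1) and (R2) are Rivin's conditions~\cite{Ri96}. No uniform gap is required in~(R2). Condition~(R3) holds in particular if $\inf\theta>0$; we do not claim that it is necessary. By K\"onig's lemma it implies that every ball in $G$ contains only finitely many vertices.
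\end{remark}

As in~\cite{BS90}, the pattern is obtained as a limit of finite configurations bounded by horocycles. We have to show that the limit does not degenerate and that it covers $U$.

\subsection{Finite configurations}

For $S\subset V$ let $E(S)$ and $C(S)$ be the sets of edges and of cells with a vertex in $S$. Let $O(S)\subset\R^2$ be the open set formed by $S$ and by the interiors of these edges and cells. Call $S$ \emph{linked} if $O(S)$ is connected, and put
\[ \ell(S)=\sum_{c\in C(S)}\ \sum_{e\subset c,\ e\notin E(S)}\theta_e .\]
The next lemma is the Euler characteristic count familiar from~\cite{BS04}.

\begin{lemma}\label{lemEuler}
Let $S$ be finite and nonempty. If $S$ is linked, then $\ell(S)>2\pi$. In any case $\sum_{e\in E(S)}(\pi-\theta_e)>\pi|S|$.
\end{lemma}

\begin{proof}
We may assume that $S$ is linked. The boundary of $O(S)$ contains a simple closed path surrounding $S$. This path does not bound a cell, so $\ell(S)>2\pi$. By~(R1) we have $2\pi|C(S)|=2\sum_{E(S)}\theta_e+\ell(S)$. Hence
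\[ \sum_{e\in E(S)}(\pi-\theta_e)-\pi|S|=\tfrac12\ell(S)-\pi\bigl(|S|-|E(S)|+|C(S)|\bigr).\]
The last bracket is the Euler characteristic of $O(S)$, which is at most $1$.
\end{proof}

Exhaust $\GG$ by finite subcomplexes $\GG_n$ homeomorphic to closed discs, and let $V_n$ be the set of interior vertices of $\GG_n$. In this section $r_v$ denotes a hyperbolic radius, with $r_v=\infty$ on $\partial\GG_n$. For an edge $vw$ consider the hyperbolic triangle with two sides $r_v,r_w$ enclosing the angle $\theta_{vw}$. Its angle $\alpha_{vw}$ at the other end of the side $r_v$ satisfies
\begin{equation}\label{eqAlpha}
\cot\alpha_{vw}=\frac{\coth r_w\sinh r_v-\cosh r_v\cos\theta_{vw}}{\sin\theta_{vw}} .
\end{equation}
So $\alpha_{vw}$ decreases in $r_v$, increases in $r_w$, and tends to $0$ as $r_v\to\infty$, uniformly in $r_w$.

\begin{lemma}\label{lemPerron}
There are radii $r^n:V_n\to(0,\infty)$ with $\sum_w\alpha_{vw}=\pi$ for all $v\in V_n$. For fixed $v$, the radii $r_v^n$ with $v\in V_n$ are bounded.
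\end{lemma}

\begin{proof}
Call $r$ a supersolution if $\sum_w\alpha_{vw}\le\pi$ on $V_n$. Large constants are supersolutions, and so is the minimum of two supersolutions. Hence their infimum $r^n$ is the limit of a decreasing sequence of supersolutions. Let $S=\{r^n=0\}$. Along this sequence, $\sum_{v\in S}\sum_w\alpha_{vw}$ tends to $\sum_{E(S)}(\pi-\theta_e)$. Lemma~\ref{lemEuler} gives $S=\emptyset$. If the inequality for $r^n$ were strict at some $v$, we could lower $r^n_v$. The bound follows from the last property of $\alpha_{vw}$ stated above.
\end{proof}

For each cell $c$ of $\GG_n$, glue the triangles of its edges around a common apex $p_c^n$. Glue the two triangles of each interior edge as mirror images. By~(R1) and Lemma~\ref{lemPerron}, the result is a complete, simply connected hyperbolic surface with geodesic boundary and without cone points. It is therefore an ideal polygon in $\D$. Call the points $p_c^n$ \emph{sites}. Let $D_v^n$ be the hyperbolic disc centered at the vertex $v$ whose boundary passes through the sites of the cells at $v$. For $v\in\partial\GG_n$ this is a horodisc.

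No site lies in the interior of a disc. Indeed, join any site to a generic point $x$ of a cell $c$ by a geodesic. Each time the geodesic passes to a new cell, it crosses the perpendicular bisector of the old and the new site. So the new site is closer to $x$ than the old one, and $p_c^n$ is a site nearest to $x$. Now let $x$ tend to a vertex of $c$.

For $v\in V_n$, each open arc between consecutive sites on $\partial D_v^n$ lies in the interior of the corresponding neighboring disc. Thus the ideal polygon spanned by these sites is cut out by the neighbors of $v$. It is a face of the convex hull $P_n\subset\Hy$ of all sites, and we denote this face by $v$. Adjacent faces from $V_n$ meet at the prescribed angle $\theta$.

\begin{lemma}\label{lemRing}
For neighbors $v,w$ we have $\liminf_n r_w^n/\min(1,r_v^n)>0$.
\end{lemma}

\begin{proof}
Suppose not, and put $\eps_n=\min(1,r_v^n)$. Along a subsequence, $r_u^n/\eps_n$ converges in $[0,\infty]$ for each $u$, with limit $0$ for $u=w$. Let $S$ be the maximal linked set of vertices with limit $0$ which contains $w$. Then $v\notin S$.

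The sites of any two fixed cells of $C(S)$ are at distance $o(\eps_n)$. Each term $\theta_e$ of $\ell(S)$ is the angle, at such a site, of a triangle whose two sides there are at least a constant times $\eps_n$. Any finite number of these triangles contain sectors with disjoint interiors, with angles $\theta_e$ and with a common radius $\eta\eps_n$, where $\eta>0$. The sectors lie in a disc of radius $(\eta+o(1))\eps_n$. Comparing areas gives $\ell(S)\le2\pi$. By Lemma~\ref{lemEuler}, $S$ is infinite.

Let $N$ be the component of the subcomplex $\R^2\setminus O(S)$ which contains $v$. Its complement is connected because $O(S)$ is connected. Since the plane is unicoherent, $\partial N$ is connected. Its total length is at most $2\pi$, so it is finite by~(R3). As the complement of $N$ is unbounded, $N$ is bounded. If $\partial N$ contains no closed path, $N$ is a tree. Otherwise (R1) and~(R2) show that $N$ is a single closed cell. In both cases
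\[ \sum_{e\subset N}(\pi-\theta_e)<\pi|V\cap N|.\]
Every other edge $us$ with $u\in N$ ends in $S$, so $\alpha_{us}\to0$ by~\eqref{eqAlpha}. On the edges of $N$ we have $\alpha_{uu'}+\alpha_{u'u}\le\pi-\theta_{uu'}$. Summing the equations of Lemma~\ref{lemPerron} over $V\cap N$ now gives a contradiction.
\end{proof}

\subsection{The limit pattern}

Place the center of a fixed disc $D^n_{v_0}$ at $0$ and pass to a subsequence. By Lemmas~\ref{lemPerron} and~\ref{lemRing} there are two cases.
\begin{itemize}
\item All $r_v^n$ have positive finite limits. Put $U=\D$ and $R_n=1$.
\item All $r_v^n$ tend to $0$, and their quotients have positive finite limits. Put $U=\C$ and dilate the $n$-th configuration by $R_n=1/r_{v_0}^n$.
\end{itemize}
In both cases we may assume that the triangles converge to nondegenerate triangles with disjoint interiors. The discs converge to distinct discs $D_v\subset U$, and the sites converge to points $p_c$ which lie in no $\inn D_v$. For each $v$, the neighbors cut out the ideal polygon spanned by the sites of the cells at $v$.

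\begin{lemma}\label{lemLimit}
For each $u\in V$ there is a finite set $W(u)$ such that, for large $n$, the disc $D_u^n$ overlaps only discs $D_v^n$ with $v\in W(u)$. The discs $D_v$ form an ideal circle pattern with angles $\theta$. The set $\Omega=\bigcup_vD_v$ is open, and the pattern is locally finite in $\Omega$.
\end{lemma}

\begin{proof}
The ball $B$ of radius $\pi$ about $u$ in $G$ is finite. Let $n$ be so large that $B$ and its neighbors lie in $V_n$. Let $z\in\inn D_u^n\cap\inn D_v^n$. By Lemma~\ref{lemRoof}, all faces of $P_n$ seen from $z$ belong to $B$, and every site on $\partial D^n_v$ is a corner of one of them. So $v$ shares a cell with a vertex of $B$. This proves the first claim.

Consequently each limit disc overlaps only finitely many others. Their spherical diameters therefore tend to $0$, since otherwise a subsequence would converge to a disc. This gives~(1) of Definition~\ref{defPattern}. Conditions~(2) and~(3) follow from the description before the lemma, because $P$ contains the convex hull of the sites.

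Every point of $\partial D_v$ other than a site lies in the interior of a neighbor. The discs of a cell cover a neighborhood of its site, by~(R1) and $\theta<\pi$. So every point of $\Omega$ has a neighborhood covered by finitely many discs, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{lemDense}
$\Omega$ is dense in $U$.
\end{lemma}

\begin{proof}
Let $A'$ be any disc with $\Omega\subset\inn A'$, and let $A_n=\{|z|\le R_n\}$. Lemma~\ref{lemSchwarz} and Remark~\ref{remFinite} give $k^n_{A_n}\le k_{A'}$, where $k^n$ refers to the $n$-th configuration. If $U=\C$, then $k^n_{A_n}(v_0)\to\infty$, so no such $A'$ exists.

If $U=\D$, we obtain $k_{\overline\D}\le k_{A'}$. Suppose $\Omega$ is not dense. Choose a disc in $\D\setminus\Omega$ whose boundary contains a point $\lambda\in\partial\Omega$, and let $A'$ be the complementary disc. There are discs $D_v$ shrinking to $\lambda$. Multiply the inequality by their Euclidean radii. By~\eqref{eqkA} the left side tends to $(1-|\lambda|^2)/2>0$ and the right side tends to $0$, a contradiction.
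\end{proof}

It remains to exclude that $\Omega$ has slits. Suppose that $\lambda\in U\setminus\Omega$. We choose two discs $A'$ and $A$ as follows. Let $A'$ be complementary to a small disc in $\inn D_{v_0}$. Then $D_v\subset\inn A'$ for $v\notin W(v_0)$. Choose $\eps>0$ with $Y=\{|z-\lambda|\le3\eps\}\subset U$.

By density, there is a finite subset of $\bigcup_u\inn D_u$ which meets the interior of every Euclidean disc of diameter at least $\eps$ that meets $Y$. Lemma~\ref{lemLimit} therefore gives a finite set $W\supset W(v_0)$ such that, for large $n$, every $D_v^n$ with $v\notin W$ which meets $Y$ has diameter less than $\eps$. Let $A$ be a disc about $\lambda$, of radius $\rho<\eps$, which is disjoint from all $D_v$ with $v\in W$. For large $n$ the following holds.
\begin{enumerate}[(a)]
\item If $D_v^n$ meets $A$, then $v\notin W$, and $v$ and its neighbors lie in $V_n$. Indeed, their discs belong to $W$ or lie in $Y$, so they are not horodiscs.
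\item $\inn A$ contains some $D_v^n$, because limit discs shrink to $\lambda$. By~(a), Lemma~\ref{lemSchwarz} and~\eqref{eqkA}, we have $-1\le k_A^n(v)\le k_{A'}(v)$ and $k_{A'}(v)>1$ whenever $D_v^n$ meets $A$.
\item Every face of $P_n$ whose disc overlaps $A$ belongs to $V_n$. Indeed, the interiors of the discs of these faces cover $\inn A$ except for the sites. So these faces form a connected set by Lemma~\ref{lemVisible}, and the claim follows from~(a) and~(b).
\end{enumerate}

For packings, smaller radii immediately give smaller distances~\cite{BS91}. For small angles $\theta$ this fails for a single pair of circles, but it can be recovered by induction. Let $d_A$ and $d_{A'}$ be the hyperbolic distances of $\inn A$ and $\inn A'$.

\begin{lemma}[Schwarz--Pick Lemma]\label{lemPick}
Let $n$ be large. If $p_b^n,p_c^n\in\inn A$ are corners of a common face of $P_n$, then $d_{A'}(p_b,p_c)\le d_A(p_b^n,p_c^n)$.
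\end{lemma}

\begin{proof}
There are finitely many such pairs, and we use induction on their distance. Put $\delta=\sinh\frac12d_A(p_b^n,p_c^n)$ and $\delta'=\sinh\frac12d_{A'}(p_b,p_c)$. Let $M\subset\inn A$ be the hyperbolic disc having the segment from $p^n_b$ to $p^n_c$ as a diameter.

\emph{Case 1: some face $v$ with both corners has a third corner in $\inn M$.} Put $K=k_A^n(v)^2-1$ and $K'=k_{A'}(v)^2-1$. Then $K\le K'$ and $K'>0$ by~(b). On a curve of constant geodesic curvature $\sqrt{1+K}$, the shortest arc between two points at distance $2\operatorname{arsinh}s$ has length $2f_K(s)$, where
\[ f_K(s)=\int_0^s\frac{dt}{\sqrt{1-Kt^2}} .\]
We have $K'\delta'^2\le1$, since $p_b$ and $p_c$ lie on $\partial D_v$. So we may assume $K'\delta^2<1$.

The third corner lies on the shortest arc. It gives two closer pairs, with values $\delta_1,\delta_2$ satisfying $f_K(\delta_1)+f_K(\delta_2)=f_K(\delta)$. The quotient $f_{K'}'/f_K'$ is nondecreasing. So $f_{K'}\circ f_K^{-1}$ is convex and vanishes at $0$, hence it is superadditive. The triangle inequality for arcs of $\partial D_v$ and the induction hypothesis now give
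\[ f_{K'}(\delta')\le f_{K'}(\delta_1')+f_{K'}(\delta_2')\le f_{K'}(\delta_1)+f_{K'}(\delta_2)\le f_{K'}(\delta).\]

\emph{Case 2: there is no such face.} If the pair is a diagonal of a face $v$, then both arcs of $\partial D_v^n$ contain corners. So $D_v^n=M$, and we put $M'=D_v$. Otherwise the pair is the common side of two faces $v,w$, and $n(M)=s\,n(D_v^n)+t\,n(D_w^n)$ for some $s,t$. A third corner of $v$ lies on $\partial D_v^n$, outside $D_w^n$ and outside $\inn M$. This gives $t\ge0$, and similarly $s\ge0$. The vector $s\,n_v+t\,n_w$ has norm $1$, since the angles agree. Let $M'$ be its disc.

In both subcases $\partial M'$ passes through $p_b$ and $p_c$, and~(b) gives
\[ \sk{n(A')}{n(M')}\ge\sk{n(A)}{n(M)}=\coth\tfrac12d_A(p_b^n,p_c^n).\]
So $\partial M'$ is a circle in $\inn A'$ of hyperbolic diameter at most $d_A(p^n_b,p^n_c)$.
\end{proof}

We also need the following theorem. Its version for points not in general position follows by perturbation.

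\begin{proposition}[Keil and Gutwin~\cite{KG92}]\label{propKG}
Any two points $x,y$ of a finite set $X\subset\C$ are joined by a polygonal path with vertices in $X$ and of length at most $2.42\,|x-y|$, such that consecutive vertices lie on the boundary of a disc with no point of $X$ in its interior.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theoUnif}]
Uniqueness of $U$ and of the pattern follows from Theorem~\ref{theoRigid}. By Lemma~\ref{lemLimit} it remains to show $\Omega=U$. Suppose that $\lambda\in U\setminus\Omega$, and choose $A$, $A'$ and $\rho$ as above.

Let $p_b,p_c$ be sites within distance $\rho/8$ of $\lambda$. For large $n$, join $p_b^n$ and $p_c^n$ by the path of Proposition~\ref{propKG}. It stays within distance $\rho/2$ of $\lambda$, where $d_A$ is comparable to the Euclidean distance. Its consecutive vertices lie on a supporting plane of $P_n$, hence on a common face. By Lemma~\ref{lemPick}, the corresponding limit sites form a chain from $p_b$ to $p_c$ of spherical length at most $C_1|p_b-p_c|$, where $C_1$ depends only on $A$ and $A'$. Consecutive sites of the chain lie in a common disc $D_v$. So if $|p_b-p_c|$ is small, the two sites are joined in $\Omega$ by a path of Euclidean length at most $C_2|p_b-p_c|$.

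With a larger constant, the same holds for any two close points $x,y\in\Omega$ within distance $\rho/10$ of $\lambda$. This is clear if the segment $[x,y]$ lies in $\Omega$. Otherwise follow the segment from $x$ until just before it leaves $\Omega$. There it meets arbitrarily small discs, and we can move to a site of one of them. Do the same from $y$, and join the two sites.

As $\Omega$ is dense, we can choose closely spaced points of $\Omega$ near the circle $|z-\lambda|=\rho/16$. Joining them in this way gives a loop in $\Omega$ which winds once around $\lambda$.

On the other hand, $\log(z-\lambda)$ has branches on each $D_v$. They can be chosen to agree for neighbors, because the discs of a cell have a common point and $\GG$ is simply connected. By Lemma~\ref{lemVisible} they then agree for any two overlapping discs. So they define a branch on $\Omega$, which contradicts the existence of the loop.
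\end{proof}

\appendix
\section{Appendix: Faces seen from an ideal point}\label{secApp}

Let $P$ be the polyhedron of a circle pattern, or a finite ideal polyhedron. A face $v$ is \emph{seen from} $z\in\Ch$ if $z\in\inn D_v$. Let $V(z)$ be the set of these faces. In both proofs we use the upper half-space model with $z=\infty$.

\begin{lemma}\label{lemVisible}
Any two faces in $V(z)$ are joined by a chain in $V(z)$ whose consecutive faces share a side.
\end{lemma}

\begin{proof}
If $V(z)\ne\emptyset$, then $P$ lies below a hemisphere. The vertical projection $O$ of $\inn P$ is open and connected. For $x\in O$ let $\tau(x)\in\Hy$ be the highest point of $P$ above $x$. By convexity, $\tau$ is continuous.

The vertical line through $x$ meets $\inn P$ below $\tau(x)$. So it crosses the plane of every face containing $\tau(x)$ transversally and continues in the outer half-space. Hence all such faces belong to $V(z)$. Conversely, the interior of each face in $V(z)$ lies in $\tau(O)$.

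Now join two given faces by the image under $\tau$ of a path in $O$ which avoids the countably many projections of vertices of $P$. This image meets finitely many faces, and they contain the required chain.
\end{proof}

The first part of the next lemma is a variant of Bridgeman's estimate for the bending under a roof~\cite{Br98}.

\begin{lemma}\label{lemRoof}
Let $P$ be a finite ideal polyhedron with vertex set $X\not\ni z$. Then the chain in Lemma~\ref{lemVisible} can be chosen such that its exterior dihedral angles add up to less than $\pi$. If $D$ is a disc with $z\in\inn D$ and $X\cap\inn D=\emptyset$, then every point of $X\cap\partial D$ is a corner of a face in $V(z)$.
\end{lemma}

\begin{proof}
The faces in $V(\infty)$ project to polygons which tile the Euclidean convex hull of $X$. Each is inscribed in a circle enclosing $X$. A point of $X\cap\partial D$ lies on a circle enclosing $X$, so it is an extreme point of the hull. This proves the second claim.

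Join two tiles by a generic segment, crossing the sides $e_1,\dots,e_m$. Both circles at $e_j$ have an arc which lies ahead of the chord $e_j$. Let $2\beta_j^-$ and $2\beta_j^+$ be the angular measures of these arcs, for the circle of the preceding and of the following tile respectively. The second arc contains a point of $X$, so it lies inside the first circle. Hence $\beta_j^+=\beta_j^--\theta_{e_j}$. The side $e_{j+1}$ cuts off a part of the second arc, so $\beta_{j+1}^-<\beta_j^+$. As all $\beta_j^\pm$ lie in $(0,\pi)$, we obtain $\sum_j\theta_{e_j}<\pi$.
\end{proof}

\end{document}
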